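\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Period and index of locally trivial torsors]{Period and index of locally trivial torsors under modular abelian varieties}
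\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cassels proved that period equals index for genus one curves with points everywhere locally. We prove the same for torsors under simple modular abelian varieties over $\Q$ of any dimension, when the analytic rank is at most one and the Galois image is large at the primes dividing the period, and in some cases of higher rank. The index is attained by a single point defined over a field with dihedral Galois closure.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a torsor under an abelian variety $A$ of dimension $g$ over a field $k$. Its \emph{period} $P(X)$ is the order of its class in $H^1(k,A)$. Its \emph{index} $I(X)$ is the greatest common divisor of the degrees of its closed points. Lang and Tate~\cite{lang-tate} showed that $P(X)\mid I(X)\mid P(X)^{2g}$. When $g=1$ and $k$ is a number field, Sharif~\cite{sharif} showed that every pair allowed by these relations occurs, for every $A$.

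The picture changes if $X$ is \emph{locally trivial}, that is, has a point over every completion of $k$. In~\cite{cassels}, Cassels proved

\begin{theorem}\label{thm:cassels}
A locally trivial genus one curve over a number field has period equal to its index.
\end{theorem}

This is the analogue of the equality of period and index for division algebras over number fields, and it raises two questions. The first is whether it persists in higher dimension. Cassels's argument produces a line bundle. For a principally polarized $A$, intersecting divisors then gives a bound of the shape $g!\,P(X)^g$; see Clark~\cite{clark}. The second question comes from the fact that a division algebra over a number field is split by a \emph{cyclic} extension of degree equal to its period. Is $X$ split by a comparably simple extension of the smallest possible degree?

We answer both questions for a large class of modular abelian varieties. Let $f=\sum a_jq^j$ be a newform of weight two on $\Gamma_0(N)$, with totally real coefficient field $E$. Let $A/\Q$ be isogenous to the quotient of $J_0(N)$ attached to $f$. Then $\dim A=[E:\Q]$, and $\cO=\End_\Q A$ is an order in $E$. Call a prime $p$ \emph{large} for $A$ if $p\geq5$, the ring $\cO/p\cO$ is a product of fields, and the image of $G_\Q$ on $A[p]$ contains $\SL_2(\cO/p\cO)$. All but finitely many primes are large if $A$ is an elliptic curve without complex multiplication~\cite{serre}, or if $N$ is squarefree~\cite{ribet}.

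\begin{theorem}\label{thm:main}
Let $n>1$ be an integer whose prime factors are large for $A$. Suppose that one of the following holds.
\begin{enumerate}
\item[(i)] $L(f,s)$ vanishes to order at most one at $s=1$.
\item[(ii)] $N$ is squarefree and prime to $n$, and above each $p\mid n$ there is a prime $\fp$ of degree one such that $a_p\notin\fp$ and $A[\fp]$ is ramified at every prime dividing $N$.
\end{enumerate}
Then every locally trivial torsor $X$ under $A$ of period $n$ has index $n$.

More precisely, let $\Gamma\subset G_\Q$ be any topologically finitely generated subgroup. Then $X$ has infinitely many points of degree $n$ which are fixed by $\Gamma$ and whose fields of definition have dihedral Galois closure of degree $2n$.
\end{theorem}

In case (i) there is no condition on the reduction of $A$, on its Tamagawa numbers, or on the size of its Tate--Shafarevich group. For examples in higher dimension in which that group has nontrivial odd part, see~\cite{agashe-stein}. For elliptic curves, (i) holds whenever some $p^\infty$-Selmer group has corank at most one, by the recent preprint~\cite{openai}; we do not use that result.

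The same proof carries the case $P=I$ of Sharif's theorem to higher dimension.

\begin{theorem}\label{thm:exist}
For $A$ and $n$ as in Theorem~\ref{thm:main}, there are infinitely many torsors under $A$ with period and index both equal to $n$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $A$, $n$ and $X$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item $X$ has a point over every field of characteristic zero whose absolute Galois group is finitely generated.
\item $X$ contains a finite subscheme with a point over every completion of $\Q$.
\item If $A$ is the Jacobian of a curve $C$ with $C(\Q)\neq\emptyset$, then every class of period $n$ in $\Br C$ which is trivial over every completion of $\Q$ has index $n$ over $\Q(C)$.
\end{enumerate}
\end{corollary}

The closest earlier result on splitting fields is that of \c{C}iperiani and Wiles~\cite{ciperiani-wiles}. They proved that a locally trivial genus one curve over $\Q$ with semistable Jacobian has a point over a solvable extension. Their theorem has no restriction on the period or the rank, but it does not give a point of minimal degree. Kolyvagin's classes~\cite{kolyvagin, mccallum} also come with splitting fields, whose degrees grow with the number of auxiliary primes. To our knowledge, the equality of period and index in Theorem~\ref{thm:main} is new for $\dim A>1$, and the existence of dihedral points of degree $n$ is new already for $\dim A=1$.

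The proof twists $A$ by a cyclic ring class character $\chi$ of an imaginary quadratic field. We choose the conductor of $\chi$ so that the class of $X$ is the only contribution to the residual Selmer group of the twist. If the twisted Heegner points have infinite order, then they force $X$ to split over the field of $\chi$. The difficulty is that we cannot prove this nonvanishing for any one given $\chi$. We therefore construct many candidates, indexed by the odd vertices of a cube. A congruence among the vertices shows that at least one candidate works.

Several ingredients are borrowed. Transverse local conditions, and the rigidity of Kolyvagin systems, are due to Kolyvagin, Mazur--Rubin and Howard~\cite{kolyvagin, mazur-rubin-ks, howard}. The comparison of Selmer groups of dihedral twists is due to Mazur--Rubin~\cite{mazur-rubin-lc}. Darmon~\cite{darmon} interpreted derived Heegner points as Taylor coefficients in a group ring. Kriz and Nordentoft~\cite{kriz-nordentoft} showed how to propagate nonvanishing from the trivial character along a product of cyclic $p$-groups. What is added here is the construction of Section~\ref{sec:blocks}, which makes such a propagation compatible with exact control of the Selmer group, and the application to the index.

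\section{Preliminary Results}

Throughout, $K$ is an imaginary quadratic field of discriminant less than $-4$ in which every prime dividing $Nn$ splits. We write $K[m]$ for its ring class field of conductor $m$, and fix a complex conjugation $\tau$. A \emph{ring class character} is a character of some $\Gal(K[m]/K)$. Conjugation by $\tau$ inverts such a character.

\subsection{Basic properties of period and index}

We first reduce to prime power period.

\begin{lemma}\label{lem:reduce}
Let $X$ have odd period $n>1$. Suppose that for each prime power $P$ exactly dividing $n$ there is a surjective ring class character $G_K\to\Z/P\Z$, trivial on $\Gamma\cap G_K$, whose field splits the corresponding primary part of $X$. Then $I(X)=n$, and $X$ has a point of degree $n$, fixed by $\Gamma$, whose field has dihedral Galois closure of degree $2n$.
\end{lemma}

\begin{proof}
The compositum $L$ of these fields splits $X$ and is dihedral of degree $2n$ over $\Q$. The image of $\Gamma$ in $\Gal(L/\Q)$ meets $\Gal(L/K)$ trivially, so it lies in a subgroup of order two. Let $F$ be the fixed field of that subgroup. Since $[L:F]=2$ and $n$ is odd, $F$ splits $X$. As $[F:\Q]=n$ and $n\mid I(X)$, every point of $X(F)$ has degree exactly $n$.
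\end{proof}

From now on we fix $P=p^r$ with $p$ large for $A$. The ring $\cO\otimes\Z_p$ is a product of unramified discrete valuation rings $\cO_\fp$, and $T_pA$ is free of rank two over it. Every polarization of $A$ is $\cO$-linear, since $E$ is totally real. After composing with a suitable totally positive element of $E$, we may fix one of degree prime to $p$.

\begin{lemma}\label{lem:image}
\leavevmode
\begin{enumerate}
\item If $F/\Q$ is Galois and solvable, then $A(F)[p]=0$.
\item The map $\Z_p[G_K]\to\End_\cO(T_pA)$ is surjective.
\item Let $F$ be obtained from $K(A[p^M])$ by adjoining $p^M$th roots of finitely many elements of $K$. Then $H^1(K,A[p^j])\to H^1(F,A[p^j])$ is injective for $j\leq M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\SL_2(\cO/p\cO)$ is perfect, so it lies in the image of $G_F$ for $F$ as in (1). This proves (1). The same group spans $M_2(\cO/p\cO)$ over $\F_p$, so (2) follows from Nakayama's lemma.

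Some element of $G_K$ acts as $-1$ on $A[p]$, and a $p$-power $\gamma$ of it acts as $-1$ on $A[p^M]$. Then $\gamma$ is central in $\Gal(K(A[p^M])/K)$. It fixes $\mu_{p^M}$, so it also acts trivially on the Kummer group $\Gal(F/K(A[p^M]))$. Inflation-restriction gives $H^1(\Gal(F/K),A[p^j])=0$, which proves (3).
\end{proof}

\subsection{Selmer groups with transverse conditions}

Let $\fp\mid p$, and put $\F=\cO/\fp$. A prime $\ell\nmid Np$ has \emph{level $M$ at $\fp$} if it is inert in $K$ and $\fp^M$ divides both $\ell+1$ and $a_\ell$. Here $M\geq1$. We write $\lambda$ for the prime of $K$ above $\ell$, and $\Frob_\ell\in G_\Q$ for a Frobenius element. It acts on the reduction of $A$ as the Frobenius endomorphism $\Fr$, and $\Fr^2-a_\ell\Fr+\ell=0$. Hence $G_{K_\lambda}$ acts trivially on $A[\fp^M]$, and $\Fr$ has eigenvalues $1$ and $-1$ on $A[\fp]$.

If $m$ is a squarefree product of inert primes, then $\Gal(K[m]/K[1])=\prod_{\ell\mid m}G_\ell$, where $G_\ell$ is cyclic of order $\ell+1$. We fix a generator $\sigma_\ell$. If $\ell\mid m$, then $G_\ell$ is both the inertia group and the decomposition group of $\lambda$ in $\Gal(K[m]/K)$. If $\ell\nmid m$, then $\lambda$ splits completely in $K[m]$.

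For $\ell$ of level $1$ at $\fp$ we have
\[
H^1(K_\lambda,A[\fp])=\Hom(G_{K_\lambda},A[\fp])=U_\ell\oplus T_\ell .
\]
Here $U_\ell$ consists of the unramified homomorphisms, and $T_\ell$ of the \emph{transverse} ones, which factor through $G_\ell$. Evaluation at $\Frob_\ell^2$ and at $\sigma_\ell$ identifies $U_\ell$ and $T_\ell$ with $A[\fp]$. Under these identifications $\Gal(K/\Q)$ acts through $\Fr$ on $U_\ell$ and through $-\Fr$ on $T_\ell$.

A superscript $\eps=\pm$ denotes an eigenspace for $\Gal(K/\Q)$, and we call $\eps$ the \emph{sign}. The local Tate pairing, made $\F$-bilinear by means of the trace, is symmetric. Both $U_\ell$ and $T_\ell$ are isotropic, the latter because a character of odd order has cup square zero. The two eigenspaces are orthogonal. So $V_\ell^\eps=U_\ell^\eps\oplus T_\ell^\eps$ is a hyperbolic plane over $\F$.

For a squarefree product $m$ of such primes, let $\Sel_\fp(m)\subset H^1(K,A[\fp])$ consist of the classes which are transverse at the primes dividing $m$ and lie in the Kummer image at all other places. These local conditions are self-dual. Poitou--Tate duality~\cite[I.4]{milne} therefore gives the following.

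\begin{lemma}\label{lem:duality}
Let $Q$ be a finite set of primes of level $1$ at $\fp$. Consider the classes of sign $\eps$ which satisfy the conditions of $\Sel_\fp(m)$ outside $Q$. Their image in $\bigoplus_{\ell\in Q}V_\ell^\eps$ is its own orthogonal complement.
\end{lemma}

\begin{lemma}\label{lem:parity}
The parity of $\dim_\F\Sel_\fp(1)^\eps$ does not depend on $\fp\mid p$, and $\dim_\F\Sel_\fp(1)$ is odd.
\end{lemma}

\begin{proof}
The two eigenspaces are the $\fp$-Selmer groups over $\Q$ of $A$ and of its quadratic twist by $K$. Neither variety has rational $p$-torsion, and the Cassels--Tate pairing is skew-symmetric~\cite{flach}. So each dimension has the parity of the $\cO_\fp$-corank of the corresponding $\fp^\infty$-Selmer group. By Nekov\'a\v{r}~\cite[Theorem 1]{nekovar}, for a weight two newform with trivial character and without complex multiplication, this corank has the parity of the order of vanishing of the $L$-function at $s=1$. Our form has no complex multiplication because $p$ is large. The two orders of vanishing have odd sum, since the primes dividing $N$ split in $K$.
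\end{proof}

Fix a nonzero vector $e_\fp^\eps\in A[\fp]$ with $\tau e_\fp^\eps=\eps e_\fp^\eps$.

\begin{lemma}\label{lem:cebotarev}
Let $F/\Q$ be a finite Galois extension containing $K(A[p^M])$. For each pair $(\fp,\eps)$, let finitely many classes $c_i\in H^1(K,A[\fp])^\eps$ be given whose restrictions to $F$ are linearly independent over $\cO/\fp$, together with scalars $b_i\in\cO/\fp$. Then there are infinitely many primes $\ell$ at which all the $c_i$ are unramified, and for which some $\Frob_\ell$ agrees with $\tau$ on $F$ and satisfies $c_i(\Frob_\ell^2)=b_ie_\fp^\eps$ for all the given classes. Such an $\ell$ has level $M$ at every $\fp\mid p$, and $\lambda$ splits completely in $F$.
\end{lemma}

\begin{proof}
The restrictions are $G_K$-equivariant homomorphisms $G_F\to A[\fp]$. Those of both signs are jointly independent. By Lemma~\ref{lem:image}(2), $G_F$ therefore maps onto the product of all their targets. Choose $\eta\in G_F$ with $c_i(\eta)=\frac12b_ie_\fp^\eps$. Then
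\[
c_i((\tau\eta)^2)=(1+\eps\tau)c_i(\eta)=b_ie_\fp^\eps .
\]
Now apply the Chebotarev density theorem to $\tau\eta$.
\end{proof}

\subsection{Twists and a splitting criterion}\label{sec:twists}

Let $m>1$ be a squarefree product of primes having level $2r$ at every $\fp\mid p$. Let $\chi\colon\Gal(K[m]/K)\to\Z/P\Z$ be surjective on each $G_\ell$ with $\ell\mid m$, and trivial on the decomposition groups above $Np$. Let $L$ be the field of $\chi$.

For a monic divisor $u\neq1$ of $1+x+\dots+x^{P-1}$ in $\Z[x]$, put
\[
A_u=A\otimes\Z[x]/(u),
\]
where $\gamma\in G_K$ acts on the second factor by $x^{\chi(\gamma)}$. This is an abelian variety over $K$ with an action of $\cO[x]$. The integer $u(1)$ is a power of $p$ between $p$ and $P$. The map
\[
\iota\colon A[u(1)]\to A_u,\qquad a\mapsto a\otimes\frac{u(x)-u(1)}{x-1}
\]
is a Galois-equivariant isomorphism onto the kernel of $x-1$. The polynomial in this formula is monic of degree $\deg u-1$. So over any field on which $\chi$ is trivial, $\iota$ extends to a split injection $A\to A_u$.

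\begin{lemma}\label{lem:local}
The kernel of $\iota_*\colon H^1(K_v,A[u(1)])\to H^1(K_v,A_u)$ is the Kummer image for $A$ if $v\nmid m$. If $v\mid m$, it consists of the homomorphisms $\gamma\mapsto\chi(\gamma)a$ with $a\in A[u(1)]$. In particular, a class in $H^1(K,A[\fp])$ lies in $\Sel_\fp(m)$ if and only if it dies in $H^1(K_v,A_u)$ for every $v$.
\end{lemma}

\begin{proof}
For $v\mid Np$, use the split injection. For $v\nmid mNp$, both groups are the unramified subgroup.

Let $v=\lambda$ divide $m$. The kernel is the image of $A_u(K_\lambda)$ under the connecting map for $x-1$. As $\lambda\nmid p$, only the $p$-power torsion of $A_u(K_\lambda)$ contributes. Inertia acts on $A_u[p^\infty]$ through all the powers of $x$, so this torsion is $A_u[x-1]$. Suppose that $(x-1)b=\iota(a)$. Then $P^2b=0$, and $G_{K_\lambda}$ acts trivially on $A[P^2]$. Hence
\[
\gamma b-b=(x^{\chi(\gamma)}-1)b=\chi(\gamma)\iota(a).
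\]
Such a homomorphism has values in $A[\fp]$ exactly when $a\in A[\fp]$, and these are the transverse classes.
\end{proof}

Write $A_j=A\otimes\Z[\zeta_j]$ for the twist given by the cyclotomic polynomial of order $p^j$, where $\zeta_j$ is a primitive $p^j$th root of unity.

\begin{proposition}\label{prop:split}
Suppose that $\Sel_\fp(m)$ has dimension one for every $\fp\mid p$, and that $A_j(K)$ is infinite for $1\leq j\leq r$. Let $S\subset H^1(K,A[P])$ consist of the classes which lie in the Kummer image at all $v\nmid m$ and have the form $\chi\cdot a$ at all $v\mid m$. Then $S$ is free of rank one over $\cO/P\cO$, and every element of $S$ dies in $H^1(L,A)$.
\end{proposition}

\begin{proof}
Take $u=1+x+\dots+x^{P-1}$ and $B=A_u$. Let $S_\fp$ be the $\fp^\infty$-Selmer group of $B$ over $K$. It is a module over the local ring $R=\cO_\fp[x]/(u)$, whose maximal ideal is $(p,x-1)$. No subquotient of $B[p^\infty]$ has nonzero $G_K$-invariants. So Lemma~\ref{lem:local} gives
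\[
S=\bigoplus_\fp S_\fp[x-1]\qquad\text{and}\qquad S_\fp[p,x-1]=\Sel_\fp(m).
\]
By Nakayama's lemma, the Pontryagin dual of $S_\fp$ is a quotient of $R$.

The variety $B$ is isogenous to $\prod A_j$. Each $A_j(K)\otimes\Q$ is a nonzero vector space over $E\otimes\Q(\zeta_j)$, which is a field because $p$ is unramified in $E$. Hence the rank of $B(K)\otimes_\cO\cO_\fp$ is at least that of $R$. It follows that the dual of $S_\fp$ is isomorphic to $R$, and that $S_\fp$ is the Kummer image of $B(K)\otimes_\cO E_\fp/\cO_\fp$.

Since $R/(x-1)=\cO_\fp/P$, the first claim follows. Also, every element of $S$ dies in $H^1(K,B)$. Over $L$ the map $\iota$ extends to a split injection $A\to B$, which gives the second claim.
\end{proof}

\section{Heegner points}

In this section we fix one prime $\fp\mid p$. A subscript $(\fp)$ denotes localization of an $\cO$-module at $\fp$.

\subsection{Derived classes}

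Let $\varphi_0\colon X_0(N)\to A$ be the composite of $z\mapsto(z)-(\infty)$ with a nonzero homomorphism $J_0(N)\to A$. Let $c\in\cO$ be a nonzero element which kills the geometric component groups of $A$ at the primes dividing $N$. Put $\varphi=c\varphi_0$, and let $y_m\in A(K[m])$ be the image under $\varphi$ of the standard Heegner point of conductor $m$. For inert $\ell\nmid mN$ and $s\in G_K$ one has
\begin{equation}\label{eq:euler}
\Tr_{G_\ell}y_{m\ell}=a_\ell y_m,\qquad sy_{m\ell}\equiv\Fr(sy_m)
\end{equation}
where the congruence is modulo any prime above $\ell$; see~\cite[Proposition 3.7]{gross}.

We treat two cases together.
\begin{itemize}
\item In the \emph{untwisted case}, $m=1$, $A'=A$ and $\varpi=p$.
\item In the \emph{twisted case}, $m$ and $\chi$ are as in Section~\ref{sec:twists}, $A'=A_j$ and $\varpi=\zeta_j-1$.
\end{itemize}
In both cases the $\varpi$-torsion of $A'[\fp^\infty]$ is $A[\fp]$.

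Fix $M$. Let $d$ run over the squarefree products of primes which have level $M$ at $\fp$ and do not divide $m$. Put $D_\ell=\sum_{i=0}^\ell i\sigma_\ell^i$ and $D_d=\prod_{\ell\mid d}D_\ell$, and define
\[
Y_d=\Tr_{K[md]/K[d]}(y_{md}\otimes1),\qquad Q_d=\sum_ssD_dY_d\in A'(K[d]).
\]
Here $s$ runs over coset representatives for $\Gal(K[d]/K[1])$ in $\Gal(K[d]/K)$. The points $Y_d$ inherit the relations~\eqref{eq:euler}, with $\Fr\otimes1$ in place of $\Fr$. Since $(\sigma_\ell-1)D_\ell=\ell+1-\Tr_{G_\ell}$, the class of $Q_d$ in $A'(K[d])_{(\fp)}/p^M$ is Galois invariant and independent of the representatives.

By Lemma~\ref{lem:image}(1), $A'(K[d])$ has no $p$-torsion. So the Kummer class of $Q_d$ descends uniquely to a class $\kappa_d\in H^1(K,A'[\fp^M])$, and
\[
\kappa_d=0\iff Q_d\in p^MA'(K[d])_{(\fp)}.
\]
The class $\kappa_d$ is represented by the cocycle
\begin{equation}\label{eq:cocycle}
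\gamma\mapsto(\gamma-1)\frac{Q_d}{p^M}-\frac{(\gamma-1)Q_d}{p^M},
\end{equation}
where the second division takes place in $A'(K[d])_{(\fp)}$.

The following properties are due to Kolyvagin; see~\cite{gross, mccallum, howard}, and~\cite{bertolini-darmon} for twists. We recall the proof.

\begin{proposition}\label{prop:derived}
\leavevmode
\begin{enumerate}
\item If $v\nmid d$, then $\kappa_d$ dies in $H^1(K_v,A')$.
\item If $\ell\mid d$, then the restriction of $\kappa_d$ to $G_{K_\lambda}$ factors through $G_\ell$, and
\[
\Fr\kappa_d(\sigma_\ell)=\kappa_{d/\ell}(\Frob_\ell^2).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
If $v\nmid d$, the image of $\kappa_d$ in $H^1(K_v,A')$ is split by the unramified extension given by $K[d]$. If $v\mid m$, this extension is trivial. Otherwise the image lies in the cohomology of the component group~\cite[I.3.8]{milne}. That group vanishes for $v\nmid N$. For $v\mid N$ it is killed by $c$, and $\kappa_d$ is $c$ times the class built from $\varphi_0$. This proves (1).

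Let $\ell\mid d$. Since $G_\ell$ is the inertia group, the reduction of $Q_d$ at $\lambda$ is $\ell(\ell+1)/2$ times a point over the residue field. So $Q_d$ is divisible by $p^M$ over the completion of $K[d]$, which proves the first assertion of (2).

Let $Z$ be a $p^M$th part of the reduction of $Q_{d/\ell}$. Then $\kappa_{d/\ell}(\Frob_\ell^2)=(\Fr^2-1)Z$. Evaluate~\eqref{eq:cocycle} on an inertia element lifting $\sigma_\ell$, and reduce at $\lambda$. The first term vanishes, and~\eqref{eq:euler} gives $\kappa_d(\sigma_\ell)=(a_\ell-(\ell+1)\Fr)Z$. Finally $\Fr(a_\ell-(\ell+1)\Fr)=-\ell(\Fr^2-1)$, and $-\ell\equiv1\pmod{p^M}$.
\end{proof}

\subsection{Rigidity}

\begin{proposition}\label{prop:rigid}
Suppose that $\Sel_\fp(md_0)$ has dimension one and that $\kappa_{d_0}=0$. Then $\kappa_d=0$ for every $d$.
\end{proposition}

\begin{proof}
Suppose not. Choose the largest $i$ such that $\varpi^i\kappa_d\neq0$ for some $d$, and put $x_d=\varpi^i\kappa_d$. These classes are killed by $\varpi$, so they lie in $H^1(K,A[\fp])$. By Proposition~\ref{prop:derived} and Lemma~\ref{lem:local}, we have $x_d\in\Sel_\fp(md)$. Moreover, for $\ell\nmid d$:
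\begin{equation}\label{eq:toggle}
x_d\text{ is zero at }\lambda\iff x_{d\ell}\text{ is zero at }\lambda .
\end{equation}
If the localization of $x_d$ has sign $\eps$, then that of $x_{d\ell}$ has sign $-\eps$.

Let $\Delta(d)$ be the set of primes dividing exactly one of $d$ and $d_0$. Choose $d$ with $x_d\neq0$ and $\Delta=\Delta(d)$ as small as possible. Then $\Delta\neq\emptyset$. If $\#\Delta(d')=\#\Delta$, then~\eqref{eq:toggle} and minimality show that $x_{d'}$ is zero at every prime of $\Delta(d')$. Hence $x_{d'}\in\Sel_\fp(md_0)$. In particular $x_d$ spans $\Sel_\fp(md_0)$, and so it has a sign $\eps$.

Fix $\ell_0\in\Delta$. By Lemma~\ref{lem:duality}, there is a nonzero class $z$ of sign $-\eps$ which satisfies the conditions of $\Sel_\fp(md_0)$ away from $\ell_0$. By Lemmas~\ref{lem:image}(3) and~\ref{lem:cebotarev}, there is a prime $w\nmid mdd_0$ of level $M$ at which both $x_d$ and $z$ are unramified and nonzero.

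Let $\ell\in\Delta$, and let $d'$ be obtained from $dw$ by inserting or deleting $\ell$. Then $\#\Delta(d')=\#\Delta$ and $w\in\Delta(d')$. So $x_{d'}$ is a multiple of $x_d$ which is zero at $w$, that is, $x_{d'}=0$. By~\eqref{eq:toggle}, $x_{dw}$ is therefore zero at every prime of $\Delta$.

It follows that the local pairing of $x_{dw}$ with $z$ vanishes at every place except $w$. At $w$ the two classes are nonzero elements of $T_w^{-\eps}$ and $U_w^{-\eps}$, so their pairing is nonzero. This contradicts global reciprocity.
\end{proof}

\subsection{The nonvanishing input}

\begin{proposition}\label{prop:input}
Under either hypothesis of Theorem~\ref{thm:main}, one can choose $K$ so that the following holds for every $p\mid n$. For some $\fp_0\mid p$, some $\varphi$ and some $M_0\geq1$, one of the untwisted classes $\kappa_d\in H^1(K,A[\fp_0^{M_0}])$ is nonzero.
\end{proposition}

\begin{proof}
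In case (i), by~\cite[Theorem B]{friedberg-hoffstein} there are infinitely many $K$ in which the primes dividing $2Nn$ split and for which $L(f/K,s)$ has a simple zero at $s=1$. By Gross--Zagier~\cite{gross-zagier}, the point $Q_1$ then has infinite order. So $\kappa_1\neq0$ for any $\fp_0$ and all large $M_0$.

In case (ii), take any $K$, and let $\fp_0$ be the given prime. We use a theorem of W.~Zhang~\cite[Theorem 9.3]{zhang}, in the following special case. Suppose that $N$ is squarefree with all its prime factors split in $K$, and that $p\geq5$ is prime to $N$ and to the discriminant of $K$. Suppose that $\fp_0$ is ordinary, and that $A[\fp_0]$ has image $\GL_2(\F_p)$ and is ramified at every prime dividing $N$. Then, for a suitable $\varphi_0$, some derived class is nonzero modulo $\fp_0$. These hypotheses hold here. The ramification condition also shows that the component groups have no $\fp_0$-torsion, so we may choose $c\notin\fp_0$. Thus the claim holds with $M_0=1$.
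\end{proof}

\section{Proof of Main Theorem}

Choose $K$ as in Proposition~\ref{prop:input}, and fix $P=p^r$ exactly dividing $n$, together with $\fp_0$, $\varphi$ and $M_0$. Let $\gamma_1,\dots,\gamma_t$ generate $\Gamma\cap G_K$ topologically.

Let $\alpha\in H^1(\Q,A[P])$ be a Selmer class. For Theorem~\ref{thm:main} it will be a lift of the $p$-primary part of $X$, and for Theorem~\ref{thm:exist} it will be zero. We regard $\alpha$ as a class over $K$. If its $\fp$-component $\alpha_\fp$ has order $p^{r_\fp}>1$, let $\Sigma_\fp\subset\Sel_\fp(1)^+$ be the line spanned by $p^{r_\fp-1}\alpha_\fp$. If $\alpha_\fp=0$, put $r_\fp=0$ and $\Sigma_\fp=0$.

By Lemma~\ref{lem:parity} we can choose an integer $k$ such that, for all $\fp\mid p$,
\[
k>\dim\Sel_\fp(1),\qquad k\equiv\dim\Sel_\fp(1)^-\pmod 2 .
\]
Put
\[
h=r(M_0+t),\qquad J=2hP+1,\qquad M=h+Jk+2r .
\]

\subsection{Choosing blocks of primes}\label{sec:blocks}

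We will choose $Jk$ distinct primes, arranged in $J$ \emph{blocks} of $k$ primes each. For $I\subset\{1,\dots,J\}$, let $m_I$ be the product of the primes in the blocks indexed by $I$. The conditions we need are as follows.

\begin{itemize}
\item[A1.] Each prime $\ell$ has level $M$ at every $\fp\mid p$, and $\alpha$ is zero at $\lambda$.
\item[A2.] For each $\ell$ there is a character $\chi_\ell\colon\Gal(K[\ell]/K)\to\Z/p^M\Z$ with $\chi_\ell(\sigma_\ell)=1$ which is trivial on the decomposition groups above $Np$.
\item[A3.] If $\#I$ is odd, then $\Sel_\fp(m_I)$ has dimension one for every $\fp\mid p$.
\item[A4.] If $\#I$ is odd and $\alpha_\fp=0$, then $\Sel_\fp(m_I)$ is spanned by a class of sign $+$ which is ramified at some prime dividing $m_I$.
\end{itemize}

\begin{lemma}\label{lem:blocks}
There are primes satisfying A1--A4, and they can be chosen outside any given finite set.
\end{lemma}

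\begin{proof}
Let $W\subset K^\times/K^{\times p^M}$ be the finite group of elements whose valuations away from $Np$ are divisible by $p^M$. Let $F_0$ be obtained from $K(A[p^M])$ by adjoining the $p^M$th roots of $W$. Let $F$ be the extension of $F_0$ cut out by the homomorphism $\alpha\colon G_{F_0}\to A[P]$. It is Galois over $\Q$. All our primes will have a Frobenius element which agrees with $\tau$ on $F$. This gives A1.

It also gives A2. Let $C$ be the quotient of $\Gal(K[\ell]/K)$ by $p^M$th powers and by the classes of the primes above $Np$. We have $G_\ell=(\cO_K/\lambda)^\times/\F_\ell^\times$. By the ideal-theoretic description of the ring class group, an element of $G_\ell$ which dies in $C$ is the residue of an element of $K^\times$ whose class lies in $W$. Such a residue is a $p^M$th power, since $\lambda$ splits completely in $F_0$. So $G_\ell/p^M\cong\Z/p^M\Z$ injects into $C$. This injection splits, because $p^M$ kills $C$. A splitting gives $\chi_\ell$.

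Next we claim that the kernel of restriction $H^1(K,A[\fp])\to H^1(F,A[\fp])$ is $\Sigma_\fp$. By Lemma~\ref{lem:image}, restriction to $F_0$ is injective and $\alpha(G_{F_0})=\bigoplus_\fp A[\fp^{r_\fp}]$. A class in the kernel restricts on $G_{F_0}$ to the composite of $\alpha$ with an equivariant map from this sum to $A[\fp]$. By Lemma~\ref{lem:image}(2), such a map is a scalar multiple of projection to $A[\fp^{r_\fp}]$ followed by $p^{r_\fp-1}$, and is zero if $r_\fp=0$. This proves the claim. Thus Lemma~\ref{lem:cebotarev} applies to any classes which are independent modulo $\Sigma_\fp$.

It remains to arrange A3 and A4. We describe what is required for one pair $(\fp,\eps)$. Lemma~\ref{lem:cebotarev} allows us to meet the requirements of all pairs at once. Put $\Sigma=\Sigma_\fp$ if $\eps=+$ and $\Sigma=0$ if $\eps=-$. Let $s=\dim(\Sel_\fp(1)^\eps/\Sigma)$.

\smallskip\noindent\emph{Step 1: auxiliary primes.}
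Choose primes $q_1,\dots,q_s$, with Frobenius $\tau$ on $F$, such that localization gives an isomorphism
\[
\Sel_\fp(1)^\eps/\Sigma\cong\bigoplus_iU^\eps_{q_i}.
\]
These primes will not belong to the blocks. Put $q=q_1\cdots q_s$. By reciprocity, a class of sign $\eps$ which satisfies the Kummer conditions away from $q$ has zero component in each $T_{q_i}^\eps$. So it lies in $\Sel_\fp(1)^\eps$. It follows that $\Sel_\fp(q)^\eps=\Sigma$.

\smallskip\noindent\emph{Step 2: an alternating matrix.}
Let $i$ denote either an auxiliary prime or a block prime. Choose isotropic vectors $u_i,w_i\in V_i^\eps$ with pairing $1$, such that $u_i$ spans the local condition of $\Sel_\fp(q)^\eps$ at $i$. For a block prime $\ell$, normalize $u_\ell$ by $u_\ell(\Frob_\ell^2)=e_\fp^\eps$.

The group $\Sigma$ is zero at $i$. So by Lemma~\ref{lem:duality} there is a class $c_i$ of sign $\eps$, unique modulo $\Sigma$, which satisfies the conditions of $\Sel_\fp(q)$ away from $i$ and has $w_i$-coordinate $1$ at $i$. Let $b_{ij}$ be the $u_j$-coordinate of $c_i$ at $j$. Reciprocity gives $b_{ij}+b_{ji}=0$, also when $i=j$. If $i$ and $j$ are both auxiliary, then $b_{ij}=0$, since $c_i\in\Sel_\fp(1)$.

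Let $H_I$ be the set consisting of the auxiliary primes and the primes dividing $m_I$. The conditions of $\Sel_\fp(m_I)^\eps$ are obtained from those of $\Sel_\fp(q)^\eps$ by replacing $u_i$ by $w_i$ for each $i\in H_I$. Therefore
\begin{equation}\label{eq:kernel}
\Sel_\fp(m_I)^\eps/\Sigma=\Bigl\{\sum_{i\in H_I}z_ic_i\ :\ \sum_{i\in H_I}z_ib_{ij}=0\text{ for all }j\in H_I\Bigr\}.
\end{equation}

\smallskip\noindent\emph{Step 3: prescribing the matrix.}
Order the primes with the auxiliary ones first, and choose the block primes one at a time. When we come to choose $\ell$, the classes $c_i$ attached to the earlier primes are independent modulo $\Sigma$. So Lemma~\ref{lem:cebotarev} lets us prescribe all the entries $b_{i\ell}$ with $i$ earlier than $\ell$.

Divide the primes into \emph{strands} as follows. For $1\leq a\leq s$, one strand consists of $q_a$ and the $a$th prime of every block. Group the remaining $k-s$ positions in pairs. Each pair gives a strand, consisting of the primes in those two positions in every block. If $k-s$ is odd, the position left over gives one \emph{extra} strand. For $i$ earlier than $j$, prescribe
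\[
b_{ij}=\begin{cases}1&\text{if $i$ and $j$ lie in the same strand,}\\0&\text{otherwise.}\end{cases}
\]
This is consistent with Step 2, since distinct auxiliary primes lie in distinct strands.

An alternating matrix with all entries above the diagonal equal to $1$ has Pfaffian $1$ if its size is even. Hence it has corank one if its size is odd. Suppose that $\#I$ is odd. Then $H_I$ meets the extra strand in an odd number of primes, and every other strand in an even number. By~\eqref{eq:kernel}, $\Sel_\fp(m_I)^\eps=\Sigma$ if $k-s$ is even. If $k-s$ is odd, then $\Sel_\fp(m_I)^\eps/\Sigma$ is spanned by one nonzero class supported on the extra strand. This class is ramified at some prime dividing $m_I$.

Finally we compare parities, using Lemma~\ref{lem:parity} and the choice of $k$. For $\eps=-$, the number $k-s$ is even. For $\eps=+$, it is even if $\alpha_\fp\neq0$ and odd if $\alpha_\fp=0$. This gives A3 and A4.
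\end{proof}

\subsection{Choosing the character}

Fix primes as in Lemma~\ref{lem:blocks}. For $I\subset\{1,\dots,J\}$, put
\[
\chi_I=\sum_{\ell\mid m_I}\chi_\ell\bmod P .
\]
For nonempty $I$, the pair $(m_I,\chi_I)$ satisfies the assumptions of Section~\ref{sec:twists}.

Let $v$ be the valuation on $\cO_{\fp_0}[\mu_P]$ with $v(p)=1$. Call a function on the subsets of $\{1,\dots,J\}$ \emph{admissible} if it is an $\cO_{\fp_0}[\mu_P]$-linear combination of functions
\[
I\mapsto\prod_{a\in I}z_a,\qquad z_1,\dots,z_J\in\mu_P .
\]
A product of admissible functions is admissible.

\begin{lemma}\label{lem:cube}
If $\Psi$ is admissible and $v(\Psi(\emptyset))<h$, then $v(\Psi(I))<h$ for some $I$ with $\#I$ odd.
\end{lemma}

\begin{proof}
Since $p$ is odd, there is a unique expansion
\[
\Psi(I)=\sum_H\widehat\Psi(H)(-1)^{\#(I\cap H)}
\]
with integral coefficients, where $H$ runs over the subsets of $\{1,\dots,J\}$. For $\Psi(I)=\prod_{a\in I}z_a$ we have
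\[
\widehat\Psi(H)=2^{-J}\prod_{a\in H}(1-z_a)\prod_{a\notin H}(1+z_a).
\]
So $v(\widehat\Psi(H))\geq\#H/P$ for every admissible $\Psi$.

Suppose that $\Psi(I)\equiv0\pmod{p^h}$ whenever $\#I$ is odd. Then the function $(1-(-1)^{\#I})\Psi(I)$ vanishes identically modulo $p^h$. Its coefficients are $\widehat\Psi(H)-\widehat\Psi(H^c)$, where $H^c$ is the complement of $H$. One of $H$ and $H^c$ has more than $hP$ elements, so its coefficient is divisible by $p^h$. Hence all the coefficients are divisible by $p^h$, and so is $\Psi(\emptyset)$.
\end{proof}

\begin{proposition}\label{prop:character}
There is a set $I$ with $\#I$ odd such that $\chi_I(\gamma_i)=0$ for $1\leq i\leq t$, and such that the twist $A_j$ formed from $\chi_I$ has infinitely many $K$-points for $1\leq j\leq r$.
\end{proposition}

\begin{proof}
We work at $\fp=\fp_0$. Let $m_*$ be the product of all the block primes, and put $G=\Gal(K[m_*]/K)$. Since $J$ is odd, $\Sel_\fp(m_*)$ has dimension one. Apply Propositions~\ref{prop:input} and~\ref{prop:rigid} in the untwisted case, at level $M_0$. They show that the untwisted point $Q_{m_*}$ is not divisible by $p^{M_0}$ in $A(K[m_*])_{(\fp)}$. This module is finitely generated and torsion-free over $\cO_{(\fp)}$, hence free. So there is a linear map
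\[
e\colon A(K[m_*])_{(\fp)}\to\cO_{(\fp)}\qquad\text{with}\qquad v(e(Q_{m_*}))<M_0 .
\]

Lift the values of each $\chi_\ell$ to integers in $[0,p^M)$, and form the polynomial
\[
\Theta=\sum_{s\in G}e(sy_{m_*})\prod_{\ell\mid m_*}X_\ell^{\chi_\ell(s)} .
\]
For $\ell'\neq\ell$ the character $\chi_{\ell'}$ is trivial on $G_\ell$. So by~\eqref{eq:euler}, $\Theta$ becomes divisible by $a_\ell$ when we set $X_\ell=1$. Hence there is a polynomial $\theta$ over $\cO_{(\fp)}$ with
\begin{equation}\label{eq:theta}
\Theta\equiv\theta\prod_{\ell\mid m_*}(X_\ell-1)\pmod{p^M}.
\end{equation}
Let $\theta_j(I)$ be the value of $\theta$ at the point where $X_\ell=\zeta_j$ for $\ell\mid m_I$ and $X_\ell=1$ for all other $\ell$. Each $\theta_j$ is admissible.

Put $d=m_*/m_I$. Let $Q_d$ be the derived point on the twist $A_j$ formed from $\chi_I$, or on $A$ itself if $I=\emptyset$. We claim that
\begin{equation}\label{eq:weights}
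Q_d\equiv\sum_{s\in G}\Bigl(\prod_{\ell\mid d}\chi_\ell(s)\Bigr)\,sy_{m_*}\otimes\zeta_j^{\chi_I(s)}\pmod{p^M}.
\end{equation}
Indeed, the right side is the sum of $\bigl(\prod_{\ell\mid d}\chi_\ell(s)\bigr)sY_d$ over $s\in\Gal(K[d]/K)$. Write $s=s_0\prod\sigma_\ell^{i_\ell}$, where $s_0$ is a coset representative. Then $\chi_\ell(s)=\chi_\ell(s_0)+i_\ell$. On expanding the product, each term which involves some $\chi_\ell(s_0)$ contains a trace over $G_\ell$, so it is divisible by $a_\ell$. The remaining term is $Q_d$.

Now differentiate~\eqref{eq:theta} once in each $X_\ell$ with $\ell\mid d$, and evaluate at the point which defines $\theta_j(I)$. By~\eqref{eq:weights}, we obtain
\begin{equation}\label{eq:value}
(e\otimes1)(Q_d)\equiv(\zeta_j-1)^{k\,\#I}\,\theta_j(I)\pmod{p^M}.
\end{equation}
Taking $I=\emptyset$ shows that $v(\theta_j(\emptyset))<M_0$.

Consider the admissible function
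\[
\Psi(I)=\prod_{j=1}^r\theta_j(I)\cdot\prod_{i=1}^t\ \sum_{z\in\mu_P}z^{\chi_I(\gamma_i)} .
\]
We have $v(\Psi(\emptyset))<rM_0+rt=h$. By Lemma~\ref{lem:cube}, there is an $I$ with $\#I$ odd and $v(\Psi(I))<h$. The last $t$ factors are then nonzero, so $\chi_I(\gamma_i)=0$ for every $i$. Also $v(\theta_j(I))<h$ for every $j$, so the right side of~\eqref{eq:value} has valuation less than $Jk+h\leq M$.

Thus, for each $j$, the twisted class $\kappa_d\in H^1(K,A_j[\fp^M])$ is nonzero. By A3, $\Sel_\fp(m_I)$ has dimension one. Proposition~\ref{prop:rigid}, in the twisted case with $m=m_I$ and $d_0=1$, shows that $\kappa_1\neq0$. This is the Kummer class of the point $Q_1\in A_j(K)$. Since $A_j(K)$ has no $p$-torsion, $Q_1$ has infinite order.
\end{proof}

\subsection{End of proof}

Let $I$ be as in Proposition~\ref{prop:character}, and let $L$ be the field of $\chi_I$. By A3, Proposition~\ref{prop:split} applies to $(m_I,\chi_I)$. Let $S$ be the group defined there.

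\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\alpha$ to be a lift of the $p$-primary part of $X$. It satisfies the Kummer condition everywhere, and by A1 it is zero at the primes dividing $m_I$. So $\alpha\in S$, and $L$ splits the $p$-primary part of $X$. The character $\chi_I$ is surjective and is trivial on $\Gamma\cap G_K$. Doing this for each $p\mid n$, we may apply Lemma~\ref{lem:reduce}. The field $L$ is ramified at the primes dividing $m_I$, and these can be chosen outside any finite set. So we obtain infinitely many points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Take $\alpha=0$. The group $S$ is free of rank one over $\cO/P\cO$, and it is stable under $\Gal(K/\Q)$. Its $p$-torsion is $\bigoplus_\fp\Sel_\fp(m_I)$, which has sign $+$ by A4. So a generator $\beta$ of $S$ has sign $+$ and descends to $H^1(\Q,A[P])$.

By A4 again, $p^{r-1}\beta$ is ramified at a prime dividing $m_I$. This is a prime of good reduction different from $p$. Hence the image of $\beta$ in $H^1(\Q,A)$ has order exactly $P$, and is nontrivial at that prime. It is split by $L$. Add these classes over all $p\mid n$, and apply Lemma~\ref{lem:reduce} with $\Gamma$ trivial. We obtain a torsor of period and index $n$. Varying the primes gives infinitely many.
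\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), let $\Gamma$ be the image in $G_\Q$ of the absolute Galois group of the field.

For (2), every element of $G_\Q$ fixes a point of $X$. Stabilizers of points are open, so by compactness finitely many of them cover $G_\Q$. The union of the corresponding closed points has a point over $\Q_v$ for every $v$ at which it is unramified. For each of the finitely many other places, add a point fixed by a decomposition group. This is possible because decomposition groups are finitely generated.

For (3), a rational point gives a decomposition $\Br C_F=\Br F\oplus H^1(F,A)$, functorial in the field $F$. A locally trivial class has zero component in $\Br\Q$, and its other component is a locally trivial torsor of period $n$. So the class is split by an extension of $\Q$ of degree $n$. Its period does not change on passing to $\Q(C)$, since $\Br C$ injects into $\Br\Q(C)$.
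\end{proof}

\section{Final remarks}

Hypotheses (i) and (ii) enter only through Proposition~\ref{prop:input}, which is a form of Kolyvagin's nonvanishing conjecture. The theorems therefore hold in any analytic rank whenever that proposition does. It is needed at only one prime above each $p$, and the nonzero class may be divisible by any power of $p$.

We have not settled the period-index problem for locally trivial torsors in general. The argument needs Heegner points, so it says nothing about abelian varieties which are not of $\GL_2$-type. It also excludes the primes $2$ and $3$, and the primes at which the Galois image is small.

Local triviality is used because we do not get to choose the conductor of $\chi$. Lemma~\ref{lem:cube} selects it from among many candidates, and there is no guarantee that a prescribed prime divides it. Splitting a torsor which is ramified at a given prime would require exactly that. It would be interesting to know whether the bound $I(X)\mid P(X)^2$, which is sharp for curves of genus one, holds at large primes for all torsors under $A$.

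\begin{thebibliography}{99}

\bibitem{agashe-stein} A. Agashe and W. Stein, \emph{Visible evidence for the Birch and Swinnerton-Dyer conjecture for modular abelian varieties of analytic rank zero}, Math. Comp. \textbf{74} (2005).

\bibitem{bertolini-darmon} M. Bertolini and H. Darmon, \emph{Kolyvagin's descent and Mordell--Weil groups over ring class fields}, J. Reine Angew. Math. \textbf{412} (1990).

\bibitem{cassels} J. W. S. Cassels, \emph{Arithmetic on curves of genus 1. IV. Proof of the Hauptvermutung}, J. Reine Angew. Math. \textbf{211} (1962).

\bibitem{ciperiani-wiles} M. \c{C}iperiani and A. Wiles, \emph{Solvable points on genus one curves}, Duke Math. J. \textbf{142} (2008).

\bibitem{clark} P. L. Clark, \emph{Period-index problems in WC-groups II: abelian varieties}, preprint, 2004.

\bibitem{darmon} H. Darmon, \emph{A refined conjecture of Mazur--Tate type for Heegner points}, Invent. Math. \textbf{110} (1992).

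\bibitem{flach} M. Flach, \emph{A generalisation of the Cassels--Tate pairing}, J. Reine Angew. Math. \textbf{412} (1990).

\bibitem{friedberg-hoffstein} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. \textbf{142} (1995).

\bibitem{gross} B. H. Gross, \emph{Kolyvagin's work on modular elliptic curves}, in $L$-functions and arithmetic (Durham, 1989), Cambridge Univ. Press, 1991.

\bibitem{gross-zagier} B. H. Gross and D. B. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986).

\bibitem{howard} B. Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. \textbf{140} (2004).

\bibitem{kolyvagin} V. A. Kolyvagin, \emph{On the structure of Selmer groups}, Math. Ann. \textbf{291} (1991).

\bibitem{kriz-nordentoft} D. Kriz and A. C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023.

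\bibitem{lang-tate} S. Lang and J. Tate, \emph{Principal homogeneous spaces over abelian varieties}, Amer. J. Math. \textbf{80} (1958).

\bibitem{mazur-rubin-ks} B. Mazur and K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. \textbf{168} (2004).

\bibitem{mazur-rubin-lc} B. Mazur and K. Rubin, \emph{Finding large Selmer rank via an arithmetic theory of local constants}, Ann. of Math. \textbf{166} (2007).

\bibitem{mccallum} W. G. McCallum, \emph{Kolyvagin's work on Shafarevich--Tate groups}, in $L$-functions and arithmetic (Durham, 1989), Cambridge Univ. Press, 1991.

\bibitem{milne} J. S. Milne, \emph{Arithmetic duality theorems}, Academic Press, 1986.

\bibitem{nekovar} J. Nekov\'a\v{r}, \emph{On the parity of ranks of Selmer groups IV}, Compos. Math. \textbf{145} (2009).

\bibitem{openai} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint, 2026, \url{github.com/openai/math}.

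\bibitem{ribet} K. A. Ribet, \emph{Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. \textbf{98} (1976).

\bibitem{serre} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972).

\bibitem{sharif} S. Sharif, \emph{Period and index of genus one curves over number fields}, preprint, 2008; extended version, \emph{Period and index of genus one curves over global fields}, Math. Ann. \textbf{354} (2012).

\bibitem{zhang} W. Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. \textbf{2} (2014).

\end{thebibliography}
\end{document}
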